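# Charged naked singularities from smooth data for the Einstein–Maxwell–charged scalar field equations in 3+1 dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every nonzero scalar field charge, we construct spherically symmetric naked singularities of the Einstein–Maxwell–charged scalar field equations that arise from $C^\infty$ asymptotically flat characteristic data with a regular center. The Maxwell field blows up along the past light cone of the singularity. The earlier charged examples, due to Zheng, have $C^{1,\alpha}$ data with $\alpha\ll1$ and a bounded Maxwell invariant on that cone. We also study the blow-up rate of the electric field. Along a sequence of spheres, smooth data exceed any prescribed rate $o(|\log r|)$, and for every $N$, data of class $C^N$ attain the rate $|\log r|$. No faster rate is possible on a cone where $2m/r$ stays away from $1$.

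## 1 Introduction

The weak cosmic censorship conjecture predicts that singularities formed from generic regular data are hidden from distant observers [4]. It is natural to ask how regular the exceptional data can be. We study this question for the Einstein–Maxwell–charged scalar field equations, normalized as in [16]:

$$
\begin{aligned}
&Ric_{\mu\nu}-\tfrac12R\,g_{\mu\nu}=2F_{\mu\alpha}F_\nu{}^{\alpha}-\tfrac12g_{\mu\nu}F_{\alpha\beta}F^{\alpha\beta}+2\Re(D_\mu\phi\overline{D_\nu\phi})-g_{\mu\nu}D^\alpha\phi\overline{D_\alpha\phi},\\
&\nabla^\mu F_{\mu\nu}=-q_0\Im(\phi\overline{D_\nu\phi}),\qquad D^\mu D_\mu\phi=0,\qquad F=dA,\qquad D=\nabla+iq_0A.
\end{aligned}\tag{1.1}
$$

**Theorem 1.1** (Rough version of Theorem 3.1). *For every $q_0\neq0$ there are smooth, spherically symmetric, asymptotically flat data on an outgoing cone from the center whose development has no trapped surface and has an incomplete future null infinity. A curvature singularity $\mathcal O$ forms at the center, and $|F_{\mu\nu}F^{\mu\nu}|\to\infty$ along its past light cone.*

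**Previous works on charged naked singularities.** The closest result is that of Zheng [16]. He constructed naked singularities for (1.1) from $C^{1,\alpha}$ data with $0<\alpha\ll1$, for which $|F_{\mu\nu}F^{\mu\nu}|\approx1$ on the past light cone of $\mathcal O$. Theorem 1.1 removes the loss of regularity and makes the Maxwell field itself singular. To our knowledge, no example with a nonzero Maxwell field and more regular data was known.

**The uncharged scalar field.** Christodoulou's self-similar naked singularities [3] have $C^{1,k^2/(1-k^2)}$ data with $k^2<1/3$. Singh [14] constructed approximately self-similar versions of them. Reiterer and Trubowitz [12] gave a computer-assisted construction of Choptuik's analytic solution on a neighborhood of the solid past light cone of the singularity. Cicortas and Kehle [5] constructed discretely self-similar exterior regions. In $2+1$ dimensions with a negative cosmological constant, Cicortas and Rodnianski [6] recently obtained locally naked singularities from $C^3$ data. Smooth examples are known for the Einstein–Euler system [8].

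**The strength of the Maxwell field.** Zheng also constructed exterior regions with $|F_{\mu\nu}F^{\mu\nu}|^{1/2}\approx|\log r|$ on the singular cone, and left open the construction of an interior. We show that this rate occurs in spacetimes with a regular interior, and that it is optimal.

**Theorem 1.2** (Rough version of Theorem 3.2). *For every $N$ there are naked singularities with $C^N$ data for which $|F_{\mu\nu}F^{\mu\nu}|^{1/2}$ attains the rate $|\log r|$ along a sequence of spheres on the singular cone. With smooth data it can exceed any given rate $o(|\log r|)$ in the same sense. The rate $|\log r|$ cannot be exceeded if $2m/r$ stays away from $1$ on the cone.*

### 1.1 Comparison with earlier constructions

A self-similar singularity has a blue-shift exponent $\kappa^2\in(0,1)$. Toward the past, the $n$-th transversal derivative of $\partial_r(r\phi)$ on the singular cone is damped at the rate $\kappa^2-n(1-\kappa^2)$. This link between blue-shift and regularity is familiar from [3, 13, 15]. It suggests that one can obtain smooth data by letting $\kappa\to1$ as the singularity is approached. Christodoulou's profiles cannot serve this purpose, since they are naked only for $\kappa^2<1/3$.

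We use profiles in which scaling rotates the phase of $\phi$ with a frequency $\omega$. This ansatz is due to Hirschmann and Eardley [9], who found numerically one profile that is smooth across the cone. We do not require smoothness of the profiles. A maximum principle and a shooting argument give a continuum of naked profiles along which $\omega\to0$ and $\kappa\to1$. Our solution moves slowly along this continuum. On the singular cone, its electric field is asymptotic to $q_0/(2\omega)$, and is therefore unbounded.

Several ingredients come from earlier work.

- The Maxwell terms are of lower order near $\mathcal O$, as in [7, 16].
- We solve backward from a truncation and pass to a limit, as in [14, 16].
- We prescribe the scalar field on the center, as in [6].
- We prescribe the transversal derivative on a curve just outside the cone. This is modeled on [13, 16].

### 1.2 Questions left open

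We do not fill in the particular exteriors of [16]. In our examples with the logarithmic rate, the electric field oscillates along the cone. We do not study stability, or the regularity of the metric on the future light cone of $\mathcal O$.

## 2 Preliminaries

### 2.1 Reduction under spherical symmetry

We use Bondi coordinates, as in [1, 2]:

$$g=-GH\,du^2-2G\,du\,dr+r^2d\sigma^2,\qquad A=A_u\,du,\qquad F=EG\,du\wedge dr .$$

The charge is $Q=r^2E$, and $F_{\mu\nu}F^{\mu\nu}=-2E^2$. The Hawking mass $m$ satisfies $\mu:=2m/r=1-H/G$. Put $h=\partial_r(r\phi)$ and $\theta=h-\phi=r\partial_r\phi$. The equations are

$$r\partial_rG=|\theta|^2G,\quad \partial_r(rH)=G(1-r^2E^2),\quad \partial_rQ=q_0r\,\Im(\phi\bar\theta),\quad \partial_rA_u=-EG,\tag{2.1}$$

$$\big(\partial_u-\tfrac12H\partial_r\big)h=\tfrac12(\partial_rH)\theta-iq_0A_uh+\tfrac i2q_0rEG\phi .\tag{2.2}$$

On the center, $Q=A_u=0$ and $G=H=c$, where $c(u)>0$ is a gauge choice.

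These equations imply (1.1). Indeed, (2.2) is the wave equation, so the current is conserved. The defect in the remaining Maxwell equation for $Q$ is then independent of $r$, and it vanishes at $r=0$. The first two equations in (2.1) are the $rr$ and $ur$ Einstein equations. The Bianchi identity gives the angular equations. It also shows that $r^2$ times the defect in the $uu$ equation is independent of $r$, hence zero.

In double-null coordinates $g=-\Omega^2du\,dv+r^2d\sigma^2$ we have $\partial_vr>0$ and $\partial_ur=-H/2$. Where $H>0$, both $m$ and $\Omega^2/|\partial_ur|$ are nonincreasing along future-directed ingoing rays; see [10, 16].

A solution that is smooth in $(u,r)$ up to $r=0$ is smooth as a four-dimensional solution. To see this, pass to orthogonal coordinates $(T,r)$ and the gauge $A_r=0$. The equations are then invariant under $(r,Q)\mapsto(-r,-Q)$, and they determine the Taylor series at $r=0$ recursively from the central values. The series of $\phi$, $\mu$, $g_{TT}$ and $A_T$ are therefore even. By Whitney's theorem these are smooth functions of $(T,r^2)$.

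### 2.2 Self-similar coordinates

Set $u=-e^{-t}$, $r=e^{-t}\rho$ and $\mathsf Mf(\rho)=\int_0^1f(\tau\rho)\,d\tau$. On each outgoing cone, $h$ and $c$ determine

$$
\begin{gathered}
\phi=\mathsf Mh,\qquad G=c\exp\int_0^\rho|\theta|^2\frac{d\rho}{\rho},\qquad E=q_0\int_0^1\tau\,\Im(\phi\bar\theta)(\tau\rho)\,d\tau,\\
H=\mathsf M\big[G(1-e^{-2t}\rho^2E^2)\big],\qquad \mathcal A=\int_0^\rho EG\,d\rho .
\end{gathered}\tag{2.3}
$$

With $V=\frac12H-\rho$ and $L=-\partial_t+V\partial_\rho$, equation (2.2) becomes

$$\mathcal N[h]:=Lh+\tfrac12H_\rho\theta+iq_0e^{-2t}\big(\mathcal Ah+\tfrac12\rho EG\phi\big)=0.\tag{2.4}$$

The characteristics of $L$ are the ingoing rays, directed toward the past.

We say that a quantity is *of order $j$* if it is bounded by a polynomial in $\rho$ and in the suprema over $[0,\rho]$ of $G$, of $|\theta|/\rho$, and of the derivatives of $h$ and $\log c$ of total order at most $j$.

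**Lemma 2.1.** *The derivatives of total order $j$ of $\phi,G,H,H_\rho,E,\mathcal A$ are of order $j$. For $n\ge1$, the quantity*

$$\partial_\rho^n\mathcal N[h]-\big(L+d_n+iq_0e^{-2t}\mathcal A\big)\partial_\rho^nh,\qquad d_n:=\tfrac{n+1}2H_\rho-n,\tag{2.5}$$

*is of order $n-1$.*

*Proof.* We use the identities

$$\partial_\rho^j\mathsf Mf=\int_0^1\tau^j(\partial_\rho^jf)(\tau\rho)\,d\tau,\qquad \rho\,\partial_\rho^j\mathsf Mf=\partial_\rho^{j-1}f-j\,\partial_\rho^{j-1}\mathsf Mf,$$

together with $G_\rho=G\theta\overline{\phi_\rho}$ and $\rho E_\rho=q_0\Im(\phi\bar\theta)-2E$. When all derivatives of $G_\rho$ fall on $\overline{\phi_\rho}$, the factor $\theta=\rho\phi_\rho$ allows us to apply the second identity. This gives the first claim.

It also shows that $\partial_\rho^nG$, $\partial_\rho^nH$, $\partial_\rho^n\mathcal A$, $\rho\partial_\rho^n\phi$, $\rho\partial_\rho^nE$ and $\rho\partial_\rho^{n+1}H$ are of order $n-1$. In (2.5), the terms $H_\rho\partial_\rho^n\phi$ and $\theta\,\partial_\rho^{n+1}H$ carry the required factor $\rho$, because $H_\rho/\rho$ and $\theta/\rho$ are of order $0$. The Maxwell terms carry it explicitly. ∎

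### 2.3 Local well-posedness

We solve (2.4), possibly with a smooth source, in either time direction on regions $0\le\rho\le\rho_1(t)$. Compatible data are given on one cone and on those lateral boundaries through which characteristics enter transversally.

By Lemma 2.1 the coefficients are as regular as $h$. On sets bounded in $C^1$, they are Lipschitz functions of $h$ in the supremum norm. Iteration along characteristics, as in [2], therefore gives local existence and uniqueness in $C^n$ for each $n\geq1$. By (2.5), the solution continues with the same regularity as long as $G$, $h$ and $\theta/\rho$ remain bounded and the entering characteristics remain uniformly transversal.

## 3 Main theorems

**Theorem 3.1.** *Let $q_0\ne0$. There are $u_0<0$ and $\phi_0\in C_c^\infty([0,\infty);\mathbb C)$ with the following property. The maximal development of the data $\phi=\phi_0(r)$ on $C_{out}=\{u=u_0\}$ is smooth, is covered by $\{u_0\le u<0,\ r\ge0\}$, and satisfies:*

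- *(Asymptotic flatness) On $C_{out}$, the charge $Q$ is constant for large $r$, and $m$ has a finite limit.*
- *(No trapped surfaces) $\partial_vr>0>\partial_ur$ everywhere.*
- *(Singularity) The center has finite proper length, and its scalar curvature has modulus $\gtrsim u^{-2}$. Exactly one ingoing cone $\underline C$ ends at $\mathcal O=\{u=r=0\}$. Along the ingoing rays outside $\underline C$, the radius has positive limits, which increase strictly from ray to ray.*
- *(Incomplete future null infinity) The ingoing null geodesics normalized by $du/ds=1$ on $C_{out}$ have uniformly bounded affine length as their starting radius tends to infinity.*
- *(Blow-up of the Maxwell field) $|E|\to\infty$ along $\underline C$.*

The normalization in the fourth item is that of [4], since $G^{-1}\partial_r$ is geodesic and $g(G^{-1}\partial_r,\partial_u-\frac12H\partial_r)=-1$.

**Theorem 3.2.** *Let $q_0\neq0$.*

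*(a) Let $f>0$ satisfy $f(s)=o(s)$ as $s\to\infty$. There is a smooth solution with the first four properties of Theorem 3.1 such that $\limsup_{r\to0}|E|/f(|\log r|)=\infty$ on $\underline C$.*

*(b) For every $N$ there is a solution with $\phi_0\in C^N_c$ and the first four properties such that*

$$0<\limsup_{r\to0}\frac{|E|}{|\log r|}<\infty\quad\text{on }\underline C .$$

*Moreover, the maximum of $|E|$ over the part of the outgoing cone $u$ that lies inside $\underline C$ is comparable to $|\log(-u)|$ as $u\to0$.*

*(c) In any spherically symmetric solution, consider an ingoing cone on which $\partial_ur<0$, $r\to0$ and $0\le\mu\le\mu_0<1$. Then $|E|\lesssim|\log r|$ on this cone as $r\to0$.*

## 4 Self-similar solutions of the uncharged equations

In this section $q_0=0$. A *profile* is a triple $(\omega,c,h)$ with $\omega,c>0$, $h\in C^1([0,\infty))$ and $h(0)>0$, such that

$$Vh'+i\omega h+\tfrac12H'\theta=0,\tag{4.1}$$

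with $V>0$ on $[0,1)$ and $V<0$ on $(1,\infty)$. Thus $e^{-i\omega t}h(\rho)$ solves (2.4), and $\rho=1$ is the singular cone. Define

$$w=\frac{\rho H'}H=\frac{\mu}{1-\mu}\ge0,\qquad p=1-\frac H{2\rho},\qquad \kappa^2=w(1)=\tfrac12H'(1),$$

$$X(\rho)=\int_0^1\tau\,\Im(\phi\bar\theta)(\tau\rho)\,d\tau,\qquad Y(\rho)=\int_0^1\tau\,\theta(\tau\rho)\,d\tau .$$

**Proposition 4.1.** *There are $\omega_0\in(0,1]$ and a set $\mathscr P$ of profiles with $\omega\le\omega_0$ such that:*

1. *For each $\omega'\in(0,\omega_0)$, the set $\mathscr P\cap\{\omega\ge\omega'\}$ is compact in $\mathbb R^2\times C^1_{loc}$. It contains a connected set on which $\omega$ takes both values $\omega'$ and $\omega_0$.*
2. *$\max(\frac9{10},1-C\sqrt\omega)\le\kappa\le\omega h(0)=1-\sqrt\omega$, and $c\le2$.*
3. *$H/\rho\to0$ and $w\to\kappa^2$ as $\rho\to\infty$, uniformly on compact subsets of $\mathscr P$.*
4. *$X(1)=\kappa^2/(2\omega)$ and $|Y(1)|=\kappa/\sqrt{4+\omega^2}$.*

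### 4.1 The autonomous system

Define $\zeta$ by $i\omega\phi=p\theta+(1-p)\zeta$. From (2.3) and (4.1),

$$
\begin{aligned}
\rho p'&=(1-p)(1-w),& \rho w'&=(1+w)(|\theta|^2-w),\\
p\,\rho\theta'&=i\omega\theta+(1-p)(\zeta+w\theta),& \rho\zeta'&=-\theta-w\zeta .
\end{aligned}\tag{4.2}
$$

The function $\mathcal C=p|\theta|^2+(1-p)|\zeta|^2-w$ satisfies $\rho\,\mathcal C'=-(1+w)\mathcal C$ and is bounded at the center. Hence it vanishes, and

$$w=p|\theta|^2+(1-p)|\zeta|^2=\omega^2|\phi|^2+p(1-p)|\theta-\zeta|^2 .\tag{4.3}$$

Put $(\Theta,Z,\Phi)=\rho^{-i\omega}(\theta,\zeta,\phi)$ and $dy=(1-p)\,d\rho/\rho$. We obtain

$$\partial_yp=1-w,\qquad p\,\partial_y\Theta=(w+i\omega)\Theta+Z,\qquad(1-p)\,\partial_yZ=-(w+i\omega)Z-\Theta,\tag{4.4}$$

where $w=p|\Theta|^2+(1-p)|Z|^2$.

Conversely, (4.4) implies $\partial_yw=(1+w)(|\Theta|^2-|Z|^2)$. Reversing the substitutions, with $H=2\rho(1-p)$ and $G=(1+w)H$, then recovers (4.1) and the differential form of (2.3).

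System (4.4) is invariant under a constant change of phase, and under the time reflection

$$(y,p,\Theta,Z)\mapsto(-y,1-p,Z,\Theta).\tag{4.5}$$

**Lemma 4.2.** *Suppose that along a solution of (4.4), $p\to0$ from either side, $\Theta$ is bounded, and $|Z|\to\kappa\in(0,1)$. Then $(\Theta,Z)$ converges to a point with $\Theta=-Z/(\kappa^2+i\omega)$. The same holds for all nearby data and frequencies, with locally uniform convergence and a continuously varying limit. If $\kappa^2>\frac12$, then $\partial_y\Theta$ also converges locally uniformly, to a value determined by the limit point.*

*Proof.* With $dy=-p\,d\tau$, the system is smooth near $p=0$:

$$\frac{dp}{d\tau}=-(1-w)p,\quad\frac{d\Theta}{d\tau}=-(w+i\omega)\Theta-Z,\quad\frac{dZ}{d\tau}=\frac p{1-p}\big((w+i\omega)Z+\Theta\big).\tag{4.6}$$

On bounded sets, $w=|Z|^2+O(|p|)$ and $dZ/d\tau=O(|p|)$. The function $W=\Theta+Z/(|Z|^2+i\omega)$ satisfies

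$$\frac{dW}{d\tau}=-(|Z|^2+i\omega)W+O(|p|).$$

So once $p$ is small and $|Z|$ is close to $\kappa$, both $p$ and $W$ decay exponentially and $Z$ converges exponentially. These conditions are open, and the rates are locally uniform. The last assertion follows from

$$\frac d{d\tau}\partial_y\Theta=-(2w-1+i\omega)\partial_y\Theta-\Theta\,\partial_yw-\partial_yZ,$$

because $\partial_yw$ and $\partial_yZ$ are smooth functions of $(p,\Theta,Z)$. ∎

### 4.2 The interior profiles

**Lemma 4.3.** *For small $\omega$, the solution of (4.1) with $c=1$ and $\omega h(0)=k:=1-\sqrt\omega$ reaches $p=0$ as in Lemma 4.2. Its limit $\kappa_{in}(\omega)$ is continuous and satisfies $1-C\sqrt\omega\le\kappa_{in}\le k$.*

*Proof.* Write (4.1) as a fixed point equation for $h'$:

$$h'=-V^{-1}\Big(ik+i\omega\int_0^\rho h'+\tfrac12H'\theta\Big).$$

On the ball $\|h'\|_\infty\le3$ we have $\theta,H'=O(\rho)$ and $V=\frac12+O(\rho)$. The map is therefore a contraction on an interval $[0,\rho_a]$ that is independent of $\omega\le1$. The solution depends continuously on $\omega$.

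While $V>0$, equation (4.1) shows that $|h|$ is nonincreasing wherever $|h|\ge|\phi|$. Since $\phi=\mathsf Mh$, it follows that $|h|,|\phi|\le h(0)$. As $p<0$, identity (4.3) gives $w\le k^2$.

By (4.2), $p$ thus reaches $0$ at some $\rho_b$ with

$$\ell:=\log(\rho_b/\rho_a)\le C/(1-k^2).$$

There $\theta$ is bounded and $|\zeta|\to\omega|\phi(\rho_b)|\le k$. Also

$$\int_{\rho_a}^{\rho_b}|\theta|^2\frac{d\rho}\rho=\log(1+w)\Big|_{\rho_a}^{\rho_b}+\int_{\rho_a}^{\rho_b}w\frac{d\rho}\rho\le1+\ell .$$

The Cauchy–Schwarz inequality gives $|\phi(\rho_b)-\phi(0)|\le C(1+\ell)\le C/\sqrt\omega$. Multiplying by $\omega$ proves the lower bound. Continuity follows from Lemma 4.2. ∎

### 4.3 The exterior profiles

For $(\omega,\beta)\in(0,1]^2$, solve (4.4) with $p=\frac12$ and $\Theta=Z=\beta$ at $y=0$. This solution is invariant under (4.5).

Let $U$ be the set of parameters for which, as $y$ decreases, the solution stays bounded with $0<p<1$ until $p\to0$ at a finite value $y=-y_1$, and $\kappa:=\lim|Z|<1$. Set $\kappa_{ex}=\kappa$ on $U$, and $\kappa_{ex}=1$ off $U$.

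**Lemma 4.4.** *The function $\kappa_{ex}$ is continuous on $(0,1]^2$, and $\kappa_{ex}\ge\beta$. There is $\beta_0>0$ with $\kappa_{ex}(\omega,\beta_0)\le\frac12$ for all $\omega$.*

*Proof.* Put $h_+=\Phi+\Theta$ and $h_-=\Phi+Z$. Then $h_+(y)=h_-(-y)$, and

$$
\begin{gathered}
p\,\partial_yh_+=i\omega h_++w(h_+-\Phi),\qquad(1-p)\,\partial_yh_-=-i\omega h_--w(h_--\Phi),\\
(1+i\omega)\Phi=ph_++(1-p)h_- .
\end{gathered}\tag{4.7}
$$

Suppose the solution is bounded on a symmetric interval where $0<p<1$. Let $S=\sup|h_+|=\sup|h_-|$, which is positive, and let $S'=S/\sqrt{1+\omega^2}<S$. By (4.7),

$$|\Phi|\le S',\qquad(1-p)\,\partial_y|h_-|\le-w\,(|h_-|-S').\tag{4.8}$$

*Step 1: a maximum principle.* For parameters in $U$, (4.8) forces $S$ to equal the value of $|h_-|$ at $-y_1$. This value is $\sqrt{1+\omega^2}\,\kappa/\omega$. Therefore

$$\omega|\Phi|\le\kappa,\qquad|\Theta|,|Z|\le3/\omega\qquad\text{on }(-y_1,y_1).\tag{4.9}$$

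At $y=0$ this gives $\kappa\ge\beta>0$. By Lemma 4.2, the set $U$ is open and $\kappa_{ex}$ is continuous on it.

*Step 2: no bounded solution with $0<p<1$ exists for all $y$.* For such a solution, $w=1-\partial_yp$ has infinite integral over every half-line. Integrating (4.8) from $-\infty$ gives $|h_-|\le S'$ everywhere. This contradicts $S'<S$.

*Step 3: continuity off $U$.* Suppose $(\omega_j,\beta_j)\in U$ converges to a point $(\omega,\beta)\in(0,1]^2$, with $\kappa_j\le\kappa_1<1$. We must show that $(\omega,\beta)\in U$.

By continuous dependence, the limiting solution satisfies (4.9) with $\kappa_1$ in place of $\kappa$, on its maximal interval in $\{0<p<1\}$. By Step 2 this interval is finite, so $p$ tends to $0$ or $1$ at its left endpoint.

By (4.3), $w\le\kappa_1^2+Cp(1-p)$. Hence $\partial_yp>0$ when $p$ is near $1$, and $p$ cannot approach $1$ as $y$ decreases. Thus $p\to0$ and $\lim|Z|=\lim\omega|\Phi|\le\kappa_1$, as required.

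*Step 4: small $\beta$.* Use (4.6) with $\tau=0$ at $y=0$, and put $Z^*(\tau)=\sup_{[0,\tau]}|Z|$. While $w\le\frac12$,

$$p\le\tfrac12e^{-\tau/2},\qquad|\Theta|\le(1+\tau)Z^*,\qquad|dZ/d\tau|\le e^{-\tau/2}(3+\tau)Z^* .$$

So $Z^*\le e^{10}\beta$ and $w\le C\beta^2$, which closes the bootstrap for small $\beta$. Then $p\to0$ at finite $y$, the function $Z$ converges, and $\Phi$ is bounded.

By (4.7), $|h_+|$ cannot grow as $y$ decreases while it exceeds $|\Phi|$. Hence $\Theta$ is bounded. The parameters therefore lie in $U$, with $\kappa\le e^{10}\beta$. ∎

### 4.4 Proof of Proposition 4.1

Choose $\omega_0$ so that $\kappa_{in}\ge\frac9{10}$ on $(0,\omega_0]$. On the rectangle $[\omega',\omega_0]\times[\beta_0,1]$, the continuous function $\kappa_{ex}(\omega,\beta)-\kappa_{in}(\omega)$ is negative at $\beta=\beta_0$ and positive at $\beta=1$. By the Leray–Schauder continuation principle [11], its zero set contains a compact connected set that meets both sides $\omega=\omega'$ and $\omega=\omega_0$.

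At each zero, rescale $\rho$ and $H$ in the interior solution so that the cone is $\rho=1$. Rotate the phase of the exterior solution so that the two limit points agree. By Lemma 4.2, the two solutions join to form a $C^1$ profile, which depends continuously on $(\omega,\beta)$ in $C^1_{loc}$. The right endpoint $y=y_1$ corresponds to $\rho=\infty$.

Let $\mathscr P$ be the set of these profiles. Items 1 and 2 follow, with $c\le H(1)=2$. Item 3 follows from Lemma 4.2 and the reflection (4.5).

For item 4, let $J=p\theta-(1-p)\zeta$. By (4.2),

$$(\rho^2J)'=(2+i\omega)\rho\theta,\qquad\big(\rho^2\,\Im(\phi\bar J)\big)'=2\rho\,\Im(\phi\bar\theta).$$

Integrate over $[0,1]$, and use $J(1)=-i\omega\phi(1)$ and $\omega|\phi(1)|=\kappa$. ∎

## 5 Interior construction

We now restore $q_0\ne0$. The region treated in this section extends slightly beyond the singular cone.

### 5.1 Setup of the perturbation

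For $\omega\le\omega_0$, consider the compact family of profiles in $\mathscr P$ with frequency in $[\omega/2,2\omega]$. Their quantities carry the subscript $*$. We choose the following positive smooth functions of $\omega$, in the order listed.

1. $\gamma=\sqrt\omega/30$. Then $\kappa_*^2\le1-20\gamma$ and $\kappa_*^2/(1+\kappa_*^2)\le\frac12-5\gamma$.
2. $R\ge2$ is such that $H_*/(2\rho)\le\gamma^2/8$ and $\mu_*\le\frac12-4\gamma$ for $\rho\ge R$.
3. $\Lambda\ge\max(1/\omega,1/c_*)$ is large enough for Lemma 5.2 below. It depends only on the bounds for the family on $[0,R]$.
4. $\delta\le1/(200\Lambda)$ is such that $\frac12H_*'$, $\mu_*$, $X_*$ and $Y_*$ differ from their values at $\rho=1$ by at most $\gamma^2$ in the *band* $|\rho-1|\le\delta$.
5. $a\le\frac12$ is such that $|V_*|\ge2a$ on $[0,1-\delta]\cup[1+\delta,R]$. We set $K=200\Lambda/a$.
6. $\epsilon$ satisfies $K\Lambda^2e^{KR}\epsilon\le a\gamma^2$. We set $\eta=\epsilon/(100\Lambda)$.

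Our two barriers are

$$B_1=\epsilon\big(e^{K\min(\rho,1-\delta)}-1\big),\qquad B_2=\epsilon\big(e^{K\rho}-1\big).$$

They satisfy $B_1\le B_2\le\rho$ on $[0,R]$.

Call $(\omega,c,h)$ an *approximate profile* if some element of $\mathscr P$ with $\omega_*\in(\omega/2,2\omega)$ satisfies

$$|\omega-\omega_*|+|c-c_*|+\|h-h_*\|_{C^1([0,R(\omega)])}<\eta(\omega).$$

We call that element its *reference profile*. Approximate profiles form an open neighborhood of $\mathscr P$ in $(0,\omega_0]\times\mathbb R\times C^1_{loc}$.

**Lemma 5.1.** *There is a path $(\omega_\sigma,c_\sigma,h_\sigma)$, $\sigma\ge1$, of approximate profiles that is smooth in $(\sigma,\rho)$ and satisfies $\omega_\sigma\to0$.*

*Proof.* Cover each compact set $\mathscr P\cap\{2^{-j-1}\le\omega/\omega_0\le2^{-j}\}$ by finitely many convex open sets of approximate profiles, on each of which the frequency varies by a factor less than $2$. Every set of this cover meets only finitely many others.

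By Proposition 4.1(1), the intersection graph contains arbitrarily long simple paths starting from the finitely many sets that meet $\{\omega=\omega_0\}$. König's lemma gives an infinite simple path, along which the frequency tends to $0$.

Pick a smooth triple in each consecutive intersection. Join these triples by line segments, parametrized so as to be constant near their endpoints. ∎

Let $\sigma(t)\to\infty$ be smooth and nondecreasing on $[t_0,\infty)$. From now on all parameters are evaluated at $\omega=\omega_{\sigma(t)}$, and dots denote $t$-derivatives. We use the gauge $c=c_{\sigma(t)}$ and the approximate solution

$$\hat h=b(t)+e^{-i\alpha(t)}h_{\sigma(t)}(\rho),\qquad\dot\alpha=\omega,\qquad\dot b=b_0\eta,\qquad b(t_0)=0,$$

where $b_0\in\{0,1\}$. Thus $0\le b\le t$. We impose three slowness conditions.

- **(S1)** $|\dot\delta|+|\dot R|\le a/2$ and $|\dot\gamma|\le\gamma^2/2$. On $[0,R]$, $|\partial_th_{\sigma(t)}|\le\eta$ and $|\partial_tB_i|\le B_i/4$.
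- **(S2)** $\Lambda/a+1/\gamma\le\log t$ and $q_0^2e^{-2t}(1+t)^2\le\eta$.
- **(S3)** Every derivative of $\log c$, of $\delta$, and of $\hat h$ on $\{\rho\le2\}$ grows at most polynomially in $t$.

Condition (S1) holds if $\sigma$ crosses each interval $[j,j+1]$ slowly enough. Conditions (S2) and (S3) hold if $t_0$ is large and each crossing begins late enough. For (S3), it suffices that the $j$-th crossing begin at a time larger than the bounds for the first $j$ derivatives along that crossing. In particular, $\sigma$ may pause at each integer for as long as we wish.

### 5.2 Consequences of the bootstrap assumption

Write $h=\hat h+\psi$.

**Lemma 5.2.** *Suppose that at time $t$ we have $|\psi|\le B$ on $[0,\rho_1]\subset[0,R]$, where $B\le\rho$ is nondecreasing. Put $\Delta=\Lambda(\mathsf MB+\eta)$. Then on this interval $|\theta|/\rho+G+|H_\rho|\le\Lambda$, and*

$$|G-G_*|+|H-H_*|+|H_\rho-H_*'|+r^2E^2\le\Delta,\tag{5.1}$$

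$$\big|E/q_0-X_*-b\,\Im(e^{i\alpha}\overline{Y_*})\big|\le(1+b)\Delta,\tag{5.2}$$

$$\big|\mathcal N[h]-(L+\tfrac12H_\rho)\psi\big|\le\tfrac12\Delta .\tag{5.3}$$

*Proof.* The constants $C$ below depend only on the reference family on $[0,R]$. The function $h-b-e^{-i\alpha}h_*$ is the sum of $\psi$ and a function of $C^1$ norm at most $\eta$. Hence

$$|\theta-e^{-i\alpha}\theta_*|\le2B+\eta\rho,\qquad|\phi-b-e^{-i\alpha}\phi_*|\le B+\eta .$$

In particular $|\theta|\le C\rho$ and $\big||\theta|^2-|\theta_*|^2\big|\le C\rho(B+\eta)$. Inserting these bounds in (2.3) gives (5.2), together with

$$|G-G_*|\le C(\mathsf MB+\eta),\qquad|G_\rho-G_*'|\le C(B+\eta).$$

We also get $|E|+|\rho E_\rho|\le C|q_0|(1+t)$. By (S2), every term containing $e^{-2t}$ in $H$, $H_\rho$ or $\mathcal N$ is then at most $C\eta$. Averaging the bounds for $G$ and $G_\rho$ proves (5.1).

Finally,

$$
\begin{aligned}
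Lh+\tfrac12H_\rho\theta-(L+\tfrac12H_\rho)\psi={}&-\tfrac12H_\rho\mathsf M\psi-\dot b-e^{-i\alpha}\partial_th_\sigma\\
&+e^{-i\alpha}\big(Vh_\sigma'+i\omega h_\sigma+\tfrac12H_\rho\theta_\sigma\big).
\end{aligned}
$$

Subtract equation (4.1) for the reference profile from the last bracket. Then (5.1) and (S1) give (5.3). ∎

If $|\psi|\le B_2$, the choice of $\epsilon$ gives $\Delta\le a\gamma^2/(100\Lambda)$. Consequently $H>0$, and

$$
\begin{aligned}
&V\ge a\ \text{ for }\rho\le1-\delta,\qquad V\le-a\ \text{ for }1+\delta\le\rho\le R,\\
&|\tfrac12H_\rho-\kappa_*^2|\le\gamma\ \text{ and }\ \mu<\tfrac12\ \text{ in the band},\\
&H/(2\rho)\le\gamma^2/4\ \text{ and }\ \mu\le\tfrac12-3\gamma\ \text{ at }\rho=R .
\end{aligned}\tag{5.4}
$$

### 5.3 Construction of region I

Region I is $\{t\ge t_0,\ 0\le\rho\le1+\delta\}$. By (5.4) and (S1), the characteristics of $L$ enter it through both lateral boundaries. Once in the band, they stay there.

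**Proposition 5.3.** *There is a smooth solution of (2.4) in region I with $|\psi|\le B_1$, and with $\psi=0$ at $\rho=0$ and at $\rho=1+\delta$.*

*Proof.* Fix a smooth function $0\le\chi\le1$ that equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. For large $T$, solve

$$\mathcal N[h]=(1-\chi(t-T))\,\mathcal N[\hat h]\tag{5.5}$$

toward the past, with $\psi=0$ for $t\ge T+1$ and on both lateral boundaries. All compatibility conditions hold, since $\hat h$ solves (5.5) for $t\ge T+1$.

*Step 1: closing the bootstrap.* Assume $|\psi|\le B_1$. Applying (5.3) to $h$ and to $\hat h$ gives

$$\big|(L+\tfrac12H_\rho)\psi\big|\le\Lambda(\mathsf MB_1+\eta).$$

We claim that

$$(L+\tfrac12H_\rho)B_1\ge2\Lambda(\mathsf MB_1+\eta).\tag{5.6}$$

For $\rho<1-\delta$, the left side is at least $(aK-\frac14-\frac12\Lambda)\epsilon e^{K\rho}\ge199\Lambda\epsilon e^{K\rho}$. The right side is at most $4\Lambda\epsilon e^{K\rho}$.

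In the band, $B_1$ is independent of $\rho$ and $\frac12H_\rho\ge\frac12$. The left side is therefore at least $B_1/4$. On the other hand,

$$\mathsf MB_1\le4(K^{-1}+\delta)B_1\le B_1/(25\Lambda),\qquad2\Lambda\eta\le B_1/50 .$$

This proves (5.6).

Each characteristic starts at a point where $\psi=0$. Comparison along it gives $|\psi|\le B_1/2$. Since $\psi$ is $C^1$ and vanishes at $\rho=0$, the function $\sup_\rho|\psi|/B_1$ is continuous in $t$, and the bootstrap closes. By §2.3, the solution exists down to $t_0$.

*Step 2: higher derivatives.* Call a quantity *tempered* if it is bounded by $Ct^M$ for some $C$ and $M$ independent of $T$. By (S2) and Lemma 5.2, the quantities $h$, $G$, $\theta/\rho$ and $1/a$ are tempered. Suppose that all derivatives of $h$ of order less than $n$ are tempered.

By (5.5) and Lemma 2.1, the difference $\partial_t^j\partial_\rho^{n-j}h-V^j\partial_\rho^nh$ is tempered for each $j\le n$. So it suffices to estimate $\partial_\rho^nh$.

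Differentiating the boundary conditions $n$ times shows that $V^n\partial_\rho^nh$ is tempered at $\rho=0$, and that $(V+\dot\delta)^n\partial_\rho^nh$ is tempered at $\rho=1+\delta$. The factors $V$ and $V+\dot\delta$ have modulus at least $a/2$ there. Hence $\partial_\rho^nh$ is tempered at the starting point of every characteristic. By (2.5) and (S3),

$$L|\partial_\rho^nh|+d_n|\partial_\rho^nh|\le Ct^M .$$

In the band, $\frac12H_\rho\to1$ uniformly as $t\to\infty$, by (5.4) and Proposition 4.1(2). Therefore

$$d_n\ge\tfrac12\quad\text{in the band, for all }t\ge t_n .\tag{5.7}$$

On the part of a characteristic where $\rho<1-\delta$, we have $\int V\,dt\le1$. There (S2) gives $\frac12-d_n\le C_n\Lambda\le C_nV\log t$. For any two times $t\le s$ on one characteristic, it follows that

$$\int_t^sd_n\ge\tfrac12(s-t)-C_n\log s .$$

The bounded interval $[t_0,t_n]$ has been absorbed into $C_n$. Integrating the transport inequality gives

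$$|\partial_\rho^nh|\le C\sup_{s\ge t}s^{M'}e^{-(s-t)/4}\le C't^{M'} .$$

This completes the induction.

*Step 3: limiting argument.* All derivatives are bounded on compact subsets of region I, uniformly in $T$. By the Arzelà–Ascoli theorem, a subsequence converges smoothly as $T\to\infty$. The limit solves (2.4). ∎

## 6 Exterior construction

Region II is $\{1+\delta\le\rho\le R\}$, and region III is $\{\rho\ge R\}$.

### 6.1 Initial data on the outgoing cone

Let $C_{out}=\{t=t_0\}$. Proposition 5.3 supplies smooth data on $[0,1+\delta]$, with $\psi=0$ at the right endpoint. Extend $\psi$ smoothly to $[0,R]$, keeping $|\psi|\le B_2/2$ for $\rho\ge1+\delta$.

Beyond $R$, first cut off $\theta$ smoothly to zero. Do this on an interval so short that $\mu\le\frac12-2\gamma(t_0)$ and $r^2E^2\le\frac1{10}$ throughout it. Then move $\phi$ to the origin along a straight segment, with $|\theta|\le\frac12$, and set $\phi=0$ afterwards.

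After the cutoff, $\Im(\phi\bar\theta)=0$, so $Q$ is constant. There,

$$r\partial_r\mu=(1-\mu)|\theta|^2-\mu+r^2E^2\le\tfrac7{20}-\mu .$$

Hence $\mu\le\frac12-2\gamma(t_0)$ for all $\rho\ge R$. The datum $\phi_0$ is smooth and compactly supported, and $m$ increases to a finite limit $m_\infty$.

**Proposition 6.1.** *The forward solution exists for all $t\ge t_0$ and $\rho\ge0$. It agrees with Proposition 5.3 in region I, and satisfies $|\psi|\le B_2$ in region II and $0\le\mu<\frac12$ in region III. Along an ingoing ray in region III, $\log r$ decreases by less than $1$.*

We work inside an arbitrary ingoing ray that starts in region III. The curve $\rho=1+\delta$ is spacelike, so uniqueness gives agreement in region I. It remains to prove a priori estimates in the other two regions.

### 6.2 Construction of region II

Assume $|\psi|\le B_2$. The operator $-L=\partial_t+|V|\partial_\rho$ is future-directed. By Lemma 5.2, (5.4) and (S1),

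$$-L|\psi|\le3\Lambda\epsilon e^{K\rho},\qquad-LB_2\ge199\Lambda\epsilon e^{K\rho}.$$

Every ray enters region II through $\rho=1+\delta$ or through $C_{out}$, and there $|\psi|\le B_2/2$. So $|\psi|\le B_2/2$ throughout, which closes the bootstrap. In particular, (5.4) holds at $\rho=R$.

### 6.3 Construction of region III

Put $P=H/(2\rho)$. Along future-directed ingoing rays,

$$\frac d{dt}\log r=-P,\qquad\frac d{dt}\log\rho=1-P .$$

Label each ray by the time $s$ at which it enters region III. Rays that start in this region on $C_{out}$ all receive the label $s=t_0$. Our bootstrap assumption is

$$\mu\le\tfrac12-\gamma(s).\tag{6.1}$$

We have $\mu\ge0$, because $H\le\mathsf MG\le G$. Equation (2.1) then gives

$$\rho\,\partial_\rho\log P\le\frac{2\mu-1}{1-\mu}\le-2\gamma(s).\tag{6.2}$$

Thus $P$ decreases in $\rho$. The distance in $\log\rho$ between two rays is therefore nondecreasing in time.

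At entry, $-\partial_s\log\rho=1-P-\dot R/R\ge\frac12$, and this lower bound persists along the ray. Integrating (6.2) on an outgoing cone from $\rho=R$, we find that on the ray labeled $s$,

$$P\le\tfrac14\gamma(t)^2\exp\Big(-\int_s^t\gamma\Big).$$

By (S1),

$$\frac d{dt}\Big(\gamma e^{-\int_s^t\gamma}\Big)\le-\tfrac12\gamma^2e^{-\int_s^t\gamma}.$$

The total decrease of $\log r$ along the ray is therefore at most $\gamma(s)/2$. Since $m$ does not increase along it,

$$\mu\le\big(\tfrac12-2\gamma(s)\big)e^{\gamma(s)/2}\le\tfrac12-\tfrac32\gamma(s).$$

This improves (6.1).

It remains to check the continuation criterion. On a bounded time interval, $G\le2H=4\rho P$ is bounded in the truncated region. Hence so is $\int|\theta|^2d\rho/\rho=\log(G/c)$. The Cauchy–Schwarz inequality then bounds $\phi$, $E$ and $\mathcal A$, and (2.1) bounds $H_\rho$.

Equation (2.4) is now a linear transport equation for $h$ with bounded coefficients. So $h$ is bounded and the solution continues. Letting the outer ray tend to infinity proves Proposition 6.1. ∎

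## 7 Proofs of the main theorems

### 7.1 Global structure

We have shown that $H>0$ everywhere, so there are no trapped surfaces. Asymptotic flatness was arranged in §6.1.

On the center, $\phi=\hat h(t,0)$ and $|\partial_t\phi|\ge\frac12$. Proper time is given by $ds=c\,du$ with $c\le3$. The center therefore has finite length. Its scalar curvature equals $-2|d\phi/ds|^2$, which has modulus $\gtrsim u^{-2}$.

The center thus cannot be continued to $u=0$. Every outgoing ray of the maximal development starts on the center, so $\{u<0\}$ is the whole maximal development.

By (5.4), (S1) and (S2), a future-directed ingoing ray that visits $\rho<1-\delta$ reaches the center. One that visits $\rho>1+\delta$ reaches region III. These two sets of rays are open, disjoint and nonempty, so some ray remains in the band forever.

This ray is unique. Indeed, $V_\rho\le-\gamma$ in the band, so two such rays would separate at least like $\exp\int\gamma$, which is unbounded. This ray is $\underline C$, and $|\log r|=t+O(\delta)$ on it. By §6.3, the rays outside it have positive limiting radii that increase strictly.

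Consider next the ray through $(t_0,R(t_0))$. Its radius stays above some $r_1>0$. Outside this ray,

$$\partial_r\log H\le\frac{\mu}{(1-\mu)r}\le\frac{4m_\infty}{r^2}.$$

So $H$ is at most $e^{4m_\infty/r_1}$ times its value on that ray at the same $u$. The total decrease $\int\frac12H\,du$ of the radius is consequently bounded by one constant $C$ on all rays farther out.

Since $\Omega^2/|\partial_ur|$ is nonincreasing, the affine length of such a ray is

$$\int_{u_0}^0\frac{\Omega^2(u,v)}{\Omega^2(u_0,v)}\,du\le\frac{2C}{H(u_0,v)}.$$

On $C_{out}$, the function $H$ has a positive limit at infinity. Future null infinity is therefore incomplete.

### 7.2 The Maxwell field

By (5.2), the choice of $\delta$, and Proposition 4.1(4), we have on $\underline C$

$$\Big|\frac E{q_0}-\frac{\kappa_*^2}{2\omega_*}-b\,\Im\big(e^{i\alpha}\overline{Y_*(1)}\big)\Big|\le2\gamma^2(1+b),\qquad|Y_*(1)|\ge\tfrac25 .\tag{7.1}$$

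*Proof of Theorem 3.1.* Take $b_0=0$. Then $b=0$, and (7.1) gives

$$E=\frac{q_0}{2\omega}\,(1+o(1))\qquad\text{on }\underline C .$$

Since $\omega\to0$, we have $|E|\to\infty$. The other properties were proved in §7.1. ∎

*Proof of Theorem 3.2(a).* Take $b_0=1$. While $\sigma$ pauses at an integer $j$, the reference profile can be kept fixed, and both $\alpha$ and $b$ increase at constant positive rates. By (7.1), $|E|\ge|q_0|b/3$ at some time in every period of $e^{i\alpha}$.

Since $f(s)=o(s)$, we can prolong the pause until $b(t)\ge j\sup_{|s-t|\le1}f(s)$ throughout its last period. Doing this for every $j$ proves the claim. ∎

*Proof of Theorem 3.2(b).* We may assume $N\ge4$. Fix one profile in $\mathscr P$ whose frequency is so small that

$$(n+1)(\kappa_*^2-\gamma)-n\ge\tfrac12\qquad\text{for }n\le N+1 .$$

Repeat the construction with a single smooth approximate profile near it in place of the path. Take $b_0=1$ and $t_0$ large, so that $b=\eta(t-t_0)$.

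Now (5.7) holds for $n\le N+1$, and Proposition 5.3 gives a $C^N$ solution. It is smooth for $\rho<1-\delta$, where the induction does not use (5.7). Sections 6 and 7.1 apply with $C^N$ in place of $C^\infty$. The assertion on $\underline C$ follows from (7.1).

For the last assertion, we claim that the values $Y_*(\rho)$, $0\le\rho\le\frac12$, span $\mathbb C$ over $\mathbb R$. Otherwise $\theta_*=(\rho^2Y_*)'/\rho$ takes values in a real line on this interval. By (4.1), $h_*'(0)$ is nonzero and imaginary, so that line is $i\mathbb R$. Then $h_*-h_*(0)$ is imaginary. The real part of (4.1) forces it to vanish, which is a contradiction.

Hence

$$\min_\alpha\max_{\rho\le1/2}\big|\Im(e^{i\alpha}\overline{Y_*(\rho)})\big|>0 .$$

Choose $\epsilon$ at the outset so small that $\Delta$ is less than half this number. Then (5.2) bounds the maximum of $|E|$ inside $\underline C$ above and below by positive multiples of $t$, for all large $t$. ∎

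*Proof of Theorem 3.2(c).* Parametrize the cone by $r$. The constraint equations [10, 16] read

$$\frac{dm}{dr}=\frac12(1-\mu)r^2|D_r\phi|^2+\frac{Q^2}{2r^2},\qquad\frac{dQ}{dr}=-q_0r^2\,\Im(\phi\overline{D_r\phi}).$$

Since $0\le m\le r/2$, we have

$$\int_0^rs^2|D_s\phi|^2ds\le\frac r{1-\mu_0},\qquad\int_0^r\frac{Q^2}{s^2}\,ds\le r .$$

The first bound shows that $|\phi|$ changes by a bounded amount on each dyadic interval. Thus $|\phi|\lesssim|\log r|$, and the Cauchy–Schwarz inequality gives

$$\int_0^r\Big|\frac{dQ}{ds}\Big|\,ds\lesssim r^2|\log r| .$$

In particular $Q$ has a limit at $r=0$. The second bound forces this limit to be zero. Therefore $|E|=|Q|/r^2\lesssim|\log r|$. ∎
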